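\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lam}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator*{\argmin}{argmin}

\title{A Barrier-Scaled Random Walk Method with Quasi-Polynomial Smoothed Complexity for Linearly-Constrained Nonconvex Optimization Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

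\begin{document}
\maketitle

\begin{abstract}
The known complexity bounds for linearly-constrained nonconvex optimization grow like a power of $\varepsilon^{-1}$ and guarantee only approximate stationarity. In the worst case, exact stationary points are CLS-hard to find and local minimizers are NP-hard to find, even for quadratic objectives. This paper shows that both tasks have quasi-polynomial complexity once the linear part of the objective and the right-hand side of the constraints carry random noise of size $\sigma$. For every objective with a Lipschitz Hessian and every constraint matrix, a barrier-scaled random walk (BSRW) method comes within distance $\varepsilon$ of a strict local minimizer in $(n/(\sigma\delta))^{\cO(\log^2n)}+\cO(\log\log\varepsilon^{-1})$ operations, with probability at least $1-\delta$. An operation is an evaluation of the objective or its derivatives, or the solution of an explicit convex subproblem. For quadratic programs the local minimizer is found exactly. No constraint qualification, error bound or strict saddle property is assumed, and no condition number of the constraints enters the bound.
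\end{abstract}

\section{Introduction}

This paper studies the cost of computing a local minimizer of the linearly-constrained nonconvex problem
\begin{equation}\label{eq:prb}
\min_z\{\phi_g(z):=f(z)+\ip gz:\ Az=b,\ z\in\cH\},\qquad \cH:=[0,1]^n,
\end{equation}
where $f$ is a smooth, possibly nonconvex, function and $A$ is an arbitrary matrix. After scaling and adding slack variables, every polytope is a feasible set of this form. Problem \eqref{eq:prb} is the composite problem of Kong and Monteiro \cite{KM} with the indicator of $\cH$ as its nonsmooth term. Under a Slater condition, their dampened augmented Lagrangian method takes $\cO(\varepsilon^{-5/2}\log\varepsilon^{-1})$ iterations to find a triple $(\hat z,\hat p,\hat v)$ with
\begin{equation}\label{eq:stat}
\hat v\in\nabla\phi_g(\hat z)+N_\cH(\hat z)+A^*\hat p,\qquad\|\hat v\|\le\varepsilon,\qquad\|A\hat z-b\|\le\varepsilon .
\end{equation}

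One would like two things that such a bound does not give: a point that is a local minimizer, and a cost that is polynomial in the number of correct digits. Both are out of reach in the worst case, under standard complexity assumptions \cite{AZ,FGHS}. We therefore use the smoothed model of Spielman and Teng \cite{ST04}. An adversary chooses $f$, $A$ and the nominal values of $(g,b)$. Only $(g,b)$ is then perturbed, by noise of size $\sigma$, and the perturbed problem has to be solved.

We show that, with probability at least $1-\delta$, either \eqref{eq:prb} is infeasible or a barrier-scaled random walk (BSRW) method uses
\begin{equation}\label{eq:bound}
\left(\frac n{\sigma\delta}\right)^{\cO(\log^2n)}
\end{equation}
operations to find a face of the feasible set and a point on it, from which Newton's method converges quadratically to a strict local minimizer of \eqref{eq:prb}. In particular, \eqref{eq:stat} holds after $\cO(\log\log\varepsilon^{-1})$ further operations.

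The method first hides $(g,b)$ behind Gaussian noise of its own, and then removes this noise in $\cO(\log n)$ levels of increasing accuracy. A point on a central path determines how much noise each coordinate retains after a level. Within a level, the linear term of the objective follows a random walk that is stopped at a random time. At such a time the next level is unlikely to move the iterate far. The retained noise then forces the number of nearly degenerate constraints to halve after every fixed number of levels.

\medskip
\emph{Related Works.} We first review worst-case results. Penalty and augmented Lagrangian methods reach \eqref{eq:stat} in $\cO(\varepsilon^{-5/2})$ iterations, up to logarithmic factors, for general convex nonsmooth terms \cite{KMM,KM,LMX}. Paper \cite{ZL} obtains $\cO(\varepsilon^{-2})$ for the feasible set of \eqref{eq:prb}, with constants that depend on an error bound for the constraints, and paper \cite{LLX} gives lower bounds for first-order methods. Interior point methods obtain the order $\varepsilon^{-3/2}$ for scaled first- and second-order conditions \cite{HLY}, and nearly $\varepsilon^{-1}$ for quadratic programs \cite{Ye}. Two questions of Pardalos and Vavasis \cite{PV} about going further have negative answers. Paper \cite{AZ} shows that approximating a local minimizer of a quadratic function over a polytope is NP-hard. Paper \cite{FGHS} shows that finding an exact KKT point of such a problem is CLS-complete.

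We next turn to perturbed problems. Spingarn and Rockafellar \cite{SR} prove that the local minimizers of a smooth nonlinear program are nondegenerate for almost all perturbations of the linear term and the right-hand side. That theorem gives neither a modulus nor an algorithm, and our result is an algorithmic version of it for linear constraints. For linear programs, paper \cite{ST03} bounds the smoothed cost of identifying the optimal basis with an interior point method. For discrete problems, quasi-polynomial and polynomial smoothed bounds on local search appear in \cite{ER,ABPW,GGM}. Paper \cite{CC} develops a smoothed analysis of classical continuous methods and leaves general nonconvex problems open. We know of no published subexponential smoothed bound for nonconvex quadratic programming over general polytopes.

Several of our tools have precedents. Random-walk perturbations of a linear objective are used for online prediction in \cite{DLN}, and the output of a randomly chosen iterate is familiar from \cite{GL}. Reading random data only as precisely as needed is the idea behind adaptive rounding \cite{BV}. Revealing a vector through Gaussian observations with adaptively chosen covariance is the mechanism of stochastic localization \cite{El}. Property (R2) below is a version of the near-monotonicity of the central path \cite{VY}, and the last step of the method rests on face identification by gradient projection \cite{BM}. Everything we need from these ideas is proved here.

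\medskip
\emph{Contributions.} Compared with the worst-case results above, the output is a strict local minimizer rather than an approximate stationary point, and the dependence on $\varepsilon$ is doubly logarithmic rather than polynomial. The price is the term \eqref{eq:bound}, which is the same for every $A$. It does not follow from a bound on a condition number of the perturbed polytope. For example, if $A=(2^{-1},\dots,2^{-n})$, then for \emph{every} feasible $b$ the hyperplane $Az=b$ passes within $2^{1-n}$ of a vertex of $\cH$. Nearly degenerate points thus survive the perturbation, and a method that sees $(g,b)$ may be led to them. The barrier scaling is the device that prevents this.

\medskip
\emph{Organization of the Paper.} Subsection~\ref{sub:not} fixes notation. Section~\ref{sec:method} states the assumptions, the method and two key propositions, and derives the main theorem from them. Section~\ref{sec:analysis} proves the propositions. Section~\ref{sec:concl} lists what remains open, and the appendix treats strict feasibility.

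\subsection{Basic Notations and Definitions}\label{sub:not}

Norms are Euclidean unless marked, $N_\cH$ is the normal cone of $\cH$, $\one$ is the vector of ones, and $[n]:=\{1,\dots,n\}$. Inequalities, absolute values, powers and quotients of vectors are taken coordinatewise. The symbol $\cO(\cdot)$ hides only absolute constants, and we assume $n\ge2$.

We write $\cN(s)$ for the law of a centered Gaussian vector whose coordinates are independent with standard deviations $s_i$. Two Gaussian laws with covariance $a^2I$ whose means differ by $w$ are at total variation (TV) distance at most $\|w\|/a$.

For any $b'$, let $\cF(b'):=\{z\in\cH:Az=b'\}$ and let $\Pi_{b'}$ be the projection onto $\cF(b')$. For $t\in[0,1]$, let $\gap(t):=\min\{t,1-t\}$. The slacks of $z$ are $S(z):=(z,\one-z)\in\R^{2n}$. For $\lam\in\R^{2n}$, let $(B^*\lam)_i:=\lam_i-\lam_{n+i}$, so that $\ip\lam{S(z)-S(z')}=\ip{B^*\lam}{z-z'}$. Finally, define
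\[
V(z):=\{v:Av=0,\ v_i=0\text{ whenever }z_i\in\{0,1\}\},\qquad
q_{x,g'}(z):=\ip{\nabla\phi_{g'}(x)}{z-x}+\tfrac12\|z-x\|^2 .
\]

\section{Barrier-Scaled Random Walk Method}\label{sec:method}

The first subsection below describes the input model. The second one gives the method and its complexity.

\subsection{Problem of Interest}

We consider \eqref{eq:prb} under the following assumptions:
\begin{itemize}
\item[(A1)] $f$ is twice continuously differentiable near $\cH$, and on $\cH$ we have $\|\nabla f\|\le1$, $\|\nabla^2f\|\le1$, and $\nabla^2f$ is $1$-Lipschitz;
\item[(A2)] $A\in\R^{l\times n}$ has full row rank and $\|A\|\le1$;
\item[(A3)] $(g,b)$ is random, $\E\|g\|\le n$, and there is $\sigma\in(0,1]$ such that, for every $w\in\R^{n+l}$, the laws of $(g,b)$ and $(g,b)+w$ are at TV distance at most $\|w\|/\sigma$.
\end{itemize}

Three comments are useful. First, (A3) holds if $g$ and $b-\bar b$ are independent Gaussian vectors with mean zero and covariance $\sigma^2I$, for an arbitrary nominal $\bar b$. Second, the unit bounds are a normalization. If they hold with $M\ge1$ in place of $1$, we divide the objective and the constraints by $M$, which divides $\sigma$ by $M$. Third, (A1) implies that, for $x,z\in\cH$ and any $g'$,
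\begin{equation}\label{eq:model}
\phi_{g'}(z)-\phi_{g'}(x)\le q_{x,g'}(z)\le\phi_{g'}(z)-\phi_{g'}(x)+\|z-x\|^2 .
\end{equation}
If $x\in\cF(b')$, then $x^+:=\Pi_{b'}(x-\nabla\phi_{g'}(x))$ minimizes the $1$-strongly convex function $q_{x,g'}$ over $\cF(b')$. Hence
\begin{equation}\label{eq:descent}
\phi_{g'}(x^+)-\phi_{g'}(x)\le q_{x,g'}(x^+)\le-\tfrac12\|x^+-x\|^2 .
\end{equation}

We work in exact arithmetic. Each of the following counts as one \emph{operation}: an evaluation of $\phi_g$, its gradient or its Hessian; a projection $\Pi_{b'}$; the solution of the convex problem \eqref{eq:center}; the drawing of a random vector; and a step of linear algebra, such as a linear solve or an eigenvector computation.

\subsection{BSRW Method}

Fix a failure probability $\delta\in(0,1)$ and a sufficiently large absolute constant $N_0$. Numerical inequalities below use this largeness without comment. Define
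\begin{equation}\label{eq:par}
\begin{gathered}
N:=\left\lceil\frac{N_0n}{\sigma\delta}\right\rceil,\quad L:=23+11\lfloor\log_2n\rfloor,\quad K:=N^{13(L+2)},\quad T:=\frac{K^2}{N^{10}},\quad\alpha:=K^{-3},\\
r_j:=K^{-j},\quad R_j:=K^{2-j},\quad\kappa_j:=N^{13(j+1)},\quad\beta_j:=K^{-6}N^{-3j}.
\end{gathered}
\end{equation}
Level $j\in[L]$ takes random steps of size $r_j$ and works in a ball of radius $R_j$. For $0\le j\le L$ we have $\kappa_j\le K/N^{13}$ and $K^{-7}\le\beta_j\le K^{-6}$.

A noise vector $u=(u^1,u^2,u^3)\in\R^{3n}$ changes the data by $\Lambda u:=(u^1+u^2,Au^3)$. For a scaling vector $d\in\R^n_{++}$, the noise retained after level $j$ has standard deviations
\[
\Sigma_j(d):=\left(N^{-2}r_j\one,\ \beta_jR_j^2/d,\ \beta_jd\right)\quad(0\le j<L),\qquad\Sigma_L(d):=0 .
\]
Thus, a coordinate that is held close to a bound retains much noise in its cost and little in its position. One level is the following recursive routine.

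\medskip\hrule\smallskip
\noindent\textbf{Algorithm 2.1:} $\mathrm{WALK}_j(x,g',b',s)$, where $x\in\cF(b')$ and $s\in\R^{3n}_{++}$.
\smallskip\hrule
\begin{description}
\item[Step 0 (scaling).] Abort if $\cF(b')$ does not meet the interior of $\cH$. Otherwise, compute
\begin{equation}\label{eq:center}
c:=\argmin_z\Big\{q_{x,g'}(z)-R_j^2\sum_{k=1}^{2n}\log S_k(z):Az=b'\Big\},\qquad d_i:=\min\{\gap(c_i),R_j\},
\end{equation}
and $s^+:=\Sigma_j(d)$. Abort unless $s^+\le s/2$.
\item[Step 1 (noise).] Independently, draw $\tau$ uniformly from $\{0,\dots,T-1\}$, standard Gaussian vectors $\xi_1,\dots,\xi_\tau\in\R^n$, and $u\sim\cN((s^2-(s^+)^2)^{1/2})$. Set
\[
b^+:=b'+Au^3,\quad\gamma_t:=g'+u^1+u^2+r_j(\xi_1+\dots+\xi_t),\quad y_0:=(1-\alpha)x+\alpha c+u^3 .
\]
Abort if $y_0\notin\cH$.
\item[Step 2 (walk).] For $t=0,\dots,\tau-1$, let $y^+:=\Pi_{b^+}(y_t-\nabla\phi_{\gamma_t}(y_t))$ and list the following points:
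\begin{itemize}
\item[(i)] $y_0$ and $y_t$;
\item[(ii)] the point of the segment $[y_t,y^+]$ at distance $\min\{\|y^+-y_t\|,R_{j+1}\}$ from $y_t$;
\item[(iii)] if $j<L$, the proposals of $\mathrm{WALK}_{j+1}(y_t,\gamma_t,b^+,s^+)$, run with fresh randomness (there are none if it aborts);
\item[(iv)] if $j=L$ and $V(y^+)\ne\{0\}$, the points $y^+\pm R_{L+1}v$, where $v$ minimizes $\ip v{\nabla^2f(y^+)v}$ over the unit vectors of $V(y^+)$.
\end{itemize}
Let $\cY_t$ consist of the listed points that lie in $\cH$ and within distance $R_j$ of $y_0$. Let $y_{t+1}$ minimize $\phi_{\gamma_{t+1}}$ over $\cY_t$.
\item[Step 3 (output).] Return the \emph{final state} $(y_\tau,\gamma_\tau,b^+,s^+)$ and the \emph{proposals} $(1-\alpha)(y_t-u^3)+\alpha c$ for $0\le t\le\tau$.
\end{description}
\hrule\medskip

Ties are broken by a fixed rule. All the points $y_t$ lie in $\cF(b^+)$, and all the proposals satisfy $Az=b'$. A call made as above is said to be \emph{free}. The main method makes one \emph{steered} call per level, in which $u$ is chosen so that the last level ends at the true data.

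\medskip\hrule\smallskip
\noindent\textbf{Algorithm 2.2:} BSRW method.
\smallskip\hrule
\begin{description}
\item[Step 0 (hiding the data).] Set $d_0:=\one$ and $s_0:=\Sigma_0(d_0)$. Draw $e_0\sim\cN(s_0)$ and set $(g_0,b_0):=(g,b)-\Lambda e_0$. Abort if $\cF(b_0)=\emptyset$, and otherwise set $x_0:=\Pi_{b_0}(0)$.
\item[Step 1 (steered calls).] For $j=1,\dots,L$, let $(x_j,g_j,b_j,s_j)$ be the final state of $\mathrm{WALK}_j(x_{j-1},g_{j-1},b_{j-1},s_{j-1})$, with its draw of $u$ replaced as follows. Set $\omega:=(s^+/s)^2$, draw $\zeta\sim\cN(s^+(1-\omega)^{1/2})$, and let
\[
e_j:=\omega e_{j-1}+\zeta,\qquad u:=e_{j-1}-e_j-\big(r_j(\xi_1+\dots+\xi_\tau),0,0\big),
\]
with coordinatewise products. The calls nested in a steered call are free. Abort if a steered call aborts.
\item[Step 2 (Newton steps).] Set $z_0:=\Pi_b(x_L-\nabla\phi_g(x_L))$. Generate $z_1,z_2,\dots$ by Newton's method for the restriction of $\phi_g$ to $z_0+V(z_0)$.
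\end{description}
\hrule\medskip

By induction, $(g,b)=(g_j,b_j)+\Lambda e_j$ for every $j$. Since $e_L=0$, we have $(g_L,b_L)=(g,b)$. Every objective used by the method is $\phi_g$ plus a known linear function. The method therefore needs neither the nominal data nor the splitting of $\phi_g$ into $f$ and $g$.

We now state the two key properties. The first one, proved in Subsection~\ref{sub:p1}, says that neither a gradient step nor a curvature step makes progress at the end of step~1.

\begin{prop}\label{prop:1}
Outside an event of probability $\cO(1/N)$, either $\cF(b)=\emptyset$, or the BSRW method reaches its step~2 and:
\begin{itemize}
\item[(a)] $\|z_0-x_L\|\le\sqrt K\,r_L$;
\item[(b)] if $V(z_0)\neq\{0\}$ and $v$ is the vector in (iv) for $y^+=z_0$, then each point $y=z_0\pm Kr_Lv$ that lies in $\cH$ satisfies $\phi_g(y)\ge\phi_g(z_0)+\frac34Kr_L^2$.
\end{itemize}
\end{prop}

The second one, proved in Subsection~\ref{sub:p2}, says that the active constraints have been identified with a much larger margin.

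\begin{prop}\label{prop:2}
Outside an event of probability $\cO(1/N)$, either $\cF(b)=\emptyset$, or the BSRW method reaches its step~2 and the same slacks vanish at all of the points
\[
z(w):=\Pi_b(x_L-\nabla\phi_g(x_L)+w),\qquad\|w\|\le R_L/4 .
\]
\end{prop}

Together they give the main result.

\begin{thm}\label{thm:main}
Assume (A1)--(A3). Steps 0 and 1 of the BSRW method always use $N^{\cO(\log^2n)}$ operations. With probability at least $1-\delta$ over $(g,b)$ and the draws of the method, either \eqref{eq:prb} is infeasible or there is $z^*\in\cF(b)$ such that:
\begin{itemize}
\item[(a)] $z^*$ is a strict local minimizer of \eqref{eq:prb}, and
\[
\phi_g(z)\ge\phi_g(z^*)+\frac1{4K}\|z-z^*\|^2\qquad\forall z\in\cF(b)\text{ with }\|z-z^*\|\le R_L/16;
\]
\item[(b)] the Newton iterates are feasible and $\|z_k-z^*\|\le2^{-2^k}$ for all $k\ge0$;
\item[(c)] if $f$ is quadratic, then $z_1=z^*$.
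\end{itemize}
\end{thm}

\begin{proof}
A call has fewer than $T$ walk steps, each of which makes at most one nested call. The total number of calls and steps is thus $\cO(LT^L)$. Each call and each step uses $\cO(1)$ operations, if the evaluation of a proposal is charged to the call or step that created it. The total is $\cO(K^{2L})=N^{\cO(\log^2n)}$.

Since $N\ge N_0/\delta$, the conclusions of both propositions hold with probability at least $1-\delta$. Assume that they do and that $\cF(b)\ne\emptyset$. Write $\phi=\phi_g$, $r=r_L$ and $V=V(z_0)$, and let $P$ be the orthogonal projector onto $V$. By Proposition~\ref{prop:2}, we have $z(w)-z_0\in V=V(z(w))$. The optimality condition of the projection gives $P(x_L-\nabla\phi(x_L)+w-z(w))=0$. Subtracting the same identity for $w=0$ yields $z(w)=z_0+Pw$. Hence
\[
U:=\{z_0+w:w\in V,\ \|w\|\le R_L/4\}=\{z(w):\|w\|\le R_L/4\}\subseteq\cF(b).
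\]
The identity for $w=0$ and Proposition~\ref{prop:1}(a) also give $\|P\nabla\phi(z_0)\|\le2\sqrt K\,r$.

Suppose $V\ne\{0\}$, and let $\mu$ be the least eigenvalue of $\nabla^2f(z_0)$ on $V$. Both points in Proposition~\ref{prop:1}(b) lie in $U$. Adding their Taylor expansions at $z_0$ gives
\[
\tfrac32Kr^2\le\mu K^2r^2+\tfrac13K^3r^3 .
\]
Therefore $\mu-R_L/4\ge1/K$, and $\phi$ is $(1/K)$-strongly convex on $U$. This is also true, trivially, when $V=\{0\}$.

Let $z^*$ minimize $\phi$ over $U$. Then $\|z^*-z_0\|\le K\|P\nabla\phi(z_0)\|\le2K^{3/2}r\le R_L/32$, so $P\nabla\phi(z^*)=0$. The usual estimate for Newton's method gives $\|z_{k+1}-z^*\|\le K\|z_k-z^*\|^2/2$ whenever $z_k\in U$. Since $K\|z_0-z^*\|\le1/2$, the iterates stay in $U$, and (b) and (c) follow.

Finally, let $z$ be as in (a). Then $\|z-x_L\|\le R_L/8$, so $z^+:=\Pi_b(z-\nabla\phi(z))$ equals $z(w)$ for some $w$ with $\|w\|\le R_L/4$. Thus $z^+\in U$, and \eqref{eq:descent} gives
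\[
\phi(z)\ge\phi(z^+)+\tfrac12\|z-z^+\|^2\ge\phi(z^*)+\tfrac1{2K}\|z^+-z^*\|^2+\tfrac12\|z-z^+\|^2\ge\phi(z^*)+\tfrac1{4K}\|z-z^*\|^2 .\qedhere
\]
\end{proof}

To recover a triple as in \eqref{eq:stat}, let $\hat z:=\Pi_b(z_k-\nabla\phi_g(z_k))$, let $\hat p$ be a multiplier of $Az=b$ in this projection, and let $\hat v:=z_k-\hat z+\nabla f(\hat z)-\nabla f(z_k)$. The projected gradient map is $2$-Lipschitz and fixes $z^*$. Hence $\|\hat v\|\le6\cdot2^{-2^k}$, while $A\hat z=b$ holds exactly.

\section{Convergence Analysis of the BSRW Method}\label{sec:analysis}

Subsection~\ref{sub:pre} collects deterministic facts about the barrier scaling, and Subsection~\ref{sub:walk} analyzes one random walk. The last two subsections prove the two propositions.

\subsection{Preliminary Results}\label{sub:pre}

We call $(z,\lam)\in\cF(b')\times\R_+^{2n}$ a \emph{$\varrho$-pair at $x\in\cH$ for the data $(g',b')$} if
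\[
\|z-x\|\le\varrho,\qquad\dist(\nabla\phi_{g'}(x)-B^*\lam,\ \range A^*)\le\varrho,\qquad\ip\lam{S(z)}\le\varrho^2 .
\]
By (A1), such a pair is also a $(\varrho+\|x-x'\|)$-pair at any $x'\in\cH$. The first lemma shows that the two halves of such pairs can be exchanged.

\begin{lem}\label{lem:cross}
If $(z,\lam)$ and $(z',\lam')$ are $\varrho$-pairs at the same point for the same data, then $\ip\lam{S(z')}+\ip{\lam'}{S(z)}\le6\varrho^2$. In particular, $(z,\lam')$ and $(z',\lam)$ are $3\varrho$-pairs.
\end{lem}

\begin{proof}
The sum equals $\ip\lam{S(z)}+\ip{\lam'}{S(z')}-\ip{B^*(\lam-\lam')}{z-z'}$. The vector $z-z'$ has norm at most $2\varrho$ and is orthogonal to $\range A^*$, while $B^*(\lam-\lam')$ is within $2\varrho$ of $\range A^*$.
\end{proof}

For the next two lemmas, fix a level $j$ and an input $(x,g',b')$ for which $c$ and $d$ in \eqref{eq:center} exist. Write $R=R_j$, $r=r_{j-1}=R/K$, $\phi=\phi_{g'}$, $q=q_{x,g'}$ and $\lam:=R^2/S(c)$. Assume that
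\begin{equation}\label{eq:qlow}
q\ge-R^2\quad\text{on }\cF(b').
\end{equation}
Observe that $R^2/d_i=\max\{\lam_i,\lam_{n+i},R\}$. We call a noise vector $u$ \emph{small} if
\[
\|u^1\|\le r/4,\qquad|u^2|\le\alpha R^2/d,\qquad|u^3|\le\alpha d .
\]

\begin{lem}\label{lem:center}
The following statements hold:
\begin{itemize}
\item[(a)] $q(c)\le2nR^2$, $\|c-x\|\le\sqrt{6n}\,R$, and $\ip\lam{S(z)}\le q(z)+3nR^2$ for all $z\in\cF(b')$;
\item[(b)] $(c,\lam)$ is a $\sqrt{6n}\,R$-pair at $x$ for $(g',b')$;
\item[(c)] if $u$ is small, there is a $5\sqrt n\,R$-pair $(\tilde c,\tilde\lam)$ at $x$ for $(g',b')+\Lambda u$ such that all entries of $S(\tilde c)/S(c)$ and $\tilde\lam/\lam$ lie in $[1/2,2]$.
\end{itemize}
\end{lem}

\begin{proof}
The optimality condition of \eqref{eq:center} is $\nabla\phi(x)+c-x-B^*\lam\in\range A^*$, and $\ip\lam{S(c)}=2nR^2$. Expanding $q$ at $c$ therefore gives, for $z\in\cF(b')$,
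\[
\ip\lam{S(z)}+\tfrac12\|z-c\|^2=q(z)-q(c)+2nR^2 .
\]
Statements (a) and (b) follow from this identity, \eqref{eq:qlow} and $q(x)=0$.

For (c), take $\tilde c:=c+u^3$. If $d_i<R$, then $|u_i^2|\le\alpha\max\{\lam_i,\lam_{n+i}\}$, and we change the larger of these two multipliers so that $(B^*\tilde\lam)_i=(B^*\lam)_i+u_i^2$. If $d_i=R$, then $|u^2_i|\le\alpha R$, and we change nothing. The distance to $\range A^*$ in the definition of a pair grows by at most $r/4+\alpha\sqrt nR$. Moreover, $\|u^3\|\le\alpha\sqrt nR$ and $\ip{\tilde\lam}{S(\tilde c)}\le8nR^2$.
\end{proof}

The next lemma shows that any decrease or displacement achieved after a small change of the data is visible, through a proposal, in the original data.

\begin{lem}\label{lem:transfer}
Let $u$ be small, $\gamma:=g'+u^1+u^2$, and $y_0:=(1-\alpha)x+\alpha c+u^3$. Then $y_0\in\cH$ and $\|y_0-x\|\le r/2$. Suppose also that $y\in\cF(b'+Au^3)$ satisfies $\|y-y_0\|\le R$ and $Z:=\phi_\gamma(y_0)-\phi_\gamma(y)\ge0$. Then $\hat y:=(1-\alpha)(y-u^3)+\alpha c$ lies in $\cF(b')$, $\|\hat y-x\|\le2R$, and
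\begin{equation}\label{eq:transfer}
Z+\tfrac34r\|y-y_0\|\le\phi(x)-\phi(\hat y)+r\|\hat y-x\|+2r^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $|u_i^3|\le\alpha\gap(c_i)$, all slacks of $y_0$ and $\hat y$ are nonnegative, and clearly $A\hat y=b'$. By Lemma~\ref{lem:center}(a), both $\|y_0-x\|$ and $\|\hat y-y\|$ are $\cO(\alpha\sqrt nR)$, and hence at most $r/2$. In particular, $y$ and $\hat y$ are within $2R$ of $x$. The vector $w:=y-y_0$ satisfies
\begin{equation}\label{eq:w}
(1-\alpha)w=(\hat y-x)-(2\alpha-\alpha^2)(c-x).
\end{equation}

Let $Q:=q(\hat y)+3nR^2$, so that $Q\ge2nR^2$. For $z\in\{\hat y,c\}$, Lemma~\ref{lem:center}(a) and \eqref{eq:qlow} give
\begin{gather*}
|\ip{\nabla\phi(x)}{z-x}|=\left|q(z)-\tfrac12\|z-x\|^2\right|=\cO(Q),\\
\sum_i\frac{R^2}{d_i}|z_i-x_i|\le\ip\lam{S(z)+S(x)}+R\|z-x\|_1=\cO(Q).
\end{gather*}
The second line uses $|z_i-x_i|\le S_k(z)+S_k(x)$ for $k\in\{i,n+i\}$. By \eqref{eq:w}, it follows that
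\[
\ip{u^2}w=\cO(\alpha Q),\qquad\ip{\nabla\phi(x)}w=\ip{\nabla\phi(x)}{\hat y-x}+\cO(\alpha Q).
\]
The function $\psi:=\phi-\ip{\nabla\phi(x)}\cdot$ is $2R$-Lipschitz on the part of $\cH$ within $2R$ of $x$. So $\psi(y)-\psi(\hat y)$ and $\psi(y_0)-\psi(x)$ are also $\cO(\alpha Q)$. Altogether,
\begin{equation}\label{eq:Z}
Z=\phi(x)-\phi(\hat y)-\ip{u^1}w+\cO(\alpha Q).
\end{equation}

Since $Z\ge0$, relations \eqref{eq:model} and \eqref{eq:Z} give $q(\hat y)\le5R^2+\cO(\alpha Q)$, and hence $Q=\cO(nR^2)$. The error term in \eqref{eq:Z} is then $\cO(nr^2/K)$, which is at most $r^2$. Inequality \eqref{eq:transfer} now follows from $\|u^1\|\le r/4$ and $\|w\|\le\|\hat y-x\|+r$.
\end{proof}

\subsection{Bounds on the Progress at a Random Time}\label{sub:walk}

For a call of $\mathrm{WALK}_j$ that does not abort, define
\[
Z_t:=\phi_{\gamma_t}(y_0)-\phi_{\gamma_t}(y_t),\qquad
P_t:=\max_{y\in\cY_t}\big\{\phi_{\gamma_t}(y_t)-\phi_{\gamma_t}(y)+r_j\|y-y_t\|\big\}.
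\]
We have $Z_t\ge0$ because $y_0$ is always a candidate. For the analysis we also form the set $\cY_\tau$. In a free call it uses one more free nested call. In the $j$-th steered call it uses the proposals of the $(j+1)$-th steered call, which has the appropriate input. We say that a call is \emph{unlucky} if it does not abort and
\[
\max_{t\le\tau}Z_t\le2\kappa_{j-1}r_{j-1}^2,\qquad P_\tau>\kappa_jr_j^2 .
\]

\begin{lem}\label{lem:walk}
Whatever its input, a free call is unlucky with probability at most $N^{-2}$.
\end{lem}

\begin{proof}
Condition on $u$, and continue the walk for all $T$ steps, so that $\tau$ is independent of it. Let $\Delta:=2\kappa_{j-1}r_{j-1}^2$ and $a:=\kappa_jr_j^2\le\Delta$. We have $Z_{t+1}=Z_t+M_{t+1}+G_{t+1}$, where
\[
M_{t+1}:=r_j\ip{\xi_{t+1}}{y_0-y_t},\qquad G_{t+1}:=\phi_{\gamma_{t+1}}(y_t)-\phi_{\gamma_{t+1}}(y_{t+1})\ge0 .
\]
The vector $\xi_{t+1}$ is independent of everything up to and including $\cY_t$. Hence $M_{t+1}$ is conditionally a centered Gaussian variable with standard deviation at most $r_jR_j=r_{j-1}^2$. This gives $\E\max_{t\le T}M_t\le r_{j-1}^2\sqrt{2\log T}\le\Delta$.

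Let $\hat T\ge1$ be the first time $t$ with $Z_t>\Delta$, or $T$ if there is none. Then
\[
\sum_{t=1}^{\hat T}\big(M_t+\min\{G_t,a\}\big)\le Z_{\hat T-1}+M_{\hat T}+a .
\]
By optional stopping, $\E\sum_{t\le\hat T}\min\{G_t,a\}\le3\Delta$.

Now let $y$ attain the maximum in $P_t$. With conditional probability at least $1/7$ we have $\ip{\xi_{t+1}}{y_t-y}\ge\|y_t-y\|$, and in that case $G_{t+1}\ge P_t$. The probability of an unlucky call is therefore
\[
\frac1T\sum_{t=0}^{T-1}\Prb(t<\hat T,\ P_t>a)\le\frac{21\Delta}{aT}=\frac{42}{N^3}\le N^{-2}.\qedhere
\]
\end{proof}

To apply this lemma to the steered calls, we change the probability space slightly. In the actual experiment, $e_0$ is independent of $(g,b)$. In the \emph{ideal} experiment, $(g_0,b_0)$ has the law in (A3), $e_0$ is independent of $(g_0,b_0)$, and $(g,b):=(g_0,b_0)+\Lambda e_0$. Conditioning on $e_0$ and using (A3), we see that the two experiments are at TV distance at most
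\begin{equation}\label{eq:ideal}
\E\|\Lambda e_0\|/\sigma\le2\sqrt n\,N^{-2}/\sigma\le2/N .
\end{equation}
The \emph{record} of a call consists of its $\tau$, $\xi_t$ and $u$, and all the draws of its nested calls. Let $\cG_j$ be the $\sigma$-algebra generated by $(g_0,b_0)$ and the records of the first $j$ steered calls.

\begin{lem}\label{lem:steer}
The following statements hold in the ideal experiment:
\begin{itemize}
\item[(a)] whenever $e_j$ is drawn, its conditional law given $\cG_j$ is $\cN(s_j)$;
\item[(b)] for each $j$, the probability that the $j$-th steered call is made and is unlucky is at most $3N^{-2}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) This is true for $j=0$. Assume it for $j-1$ and condition on $\cG_{j-1}$, which determines $s_{j-1}$ and $s_j=s^+$. The vectors $e_j$ and $e_{j-1}-e_j$ are jointly Gaussian. Their coordinates have variances $s_j^2$ and $s_{j-1}^2-s_j^2$, and covariances $\omega s_{j-1}^2-s_j^2=0$. So the two vectors are independent. The record of the call depends only on $e_{j-1}-e_j$ and on independent draws, which proves (a) for $j$.

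(b) Given $\cG_{j-1}$, the vector $e_{j-1}-e_j$ has the law of $u$ in a free call. Given also $\tau$ and the $\xi_t$, steering only translates $u^1$, whose coordinates have a common standard deviation of at least $N^{-2}r_{j-1}/2$. The expected length of the translation is at most $r_j\sqrt{nT}=\sqrt n\,N^{-5}r_{j-1}$. So the conditional law of the record is within TV distance $N^{-2}$ of that of a free call. The same holds for call $j+1$ given $\cG_j$. Replacing both calls by free ones changes the probability by at most $2N^{-2}$, and Lemma~\ref{lem:walk} applies.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:1}}\label{sub:p1}

Let $c_j$, $d_j$ and $\lam_j:=R_j^2/S(c_j)$ be the vectors computed by the $j$-th steered call. We say that a run of the method is \emph{regular} if it reaches step~2 and, for every $j\in[L]$:
\begin{itemize}
\item[(R1)] $q_{x_{j-1},g_{j-1}}\ge-R_j^2$ on $\cF(b_{j-1})$;
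\item[(R2)] $d_j\le N^2d_{j-1}$ and $R_j^2/d_j\le N^2R_{j-1}^2/d_{j-1}$;
\item[(R3)] $e_{j-1}$ and $e_{j-1}-e_j$ are small for the $j$-th steered call;
\item[(R4)] in that call, $\|x_j-y_0\|\le R_j/2$ and $\|x_j-x_{j-1}\|\le3R_j/4$;
\item[(R5)] in that call, $P_\tau\le\kappa_jr_j^2$.
\end{itemize}

We note two consequences of (R4) and (R5) at a single level $j$. First, by (R4), every point listed at time $\tau$ that lies in $\cH$ and within $2R_{j+1}$ of $x_j$ belongs to $\cY_\tau$. Second, let $x_j^+:=\Pi_{b_j}(x_j-\nabla\phi_{g_j}(x_j))$ and let $y$ be the point (ii) at time $\tau$. By convexity $q_{x_j,g_j}(y)\le0$, so $\phi_{g_j}(y)\le\phi_{g_j}(x_j)$. Then (R5) gives $\|y-x_j\|\le\kappa_jr_j<R_{j+1}$, which means that $y=x_j^+$. Using (R5) again, together with \eqref{eq:descent}, we get
\begin{equation}\label{eq:approx}
\tfrac12\|x_j^+-x_j\|^2\le-\min_{\cF(b_j)}q_{x_j,g_j}\le\kappa_jr_j^2 .
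\end{equation}

\begin{lem}\label{lem:regular}
The probability that $\cF(b)\ne\emptyset$ and the run is not regular is $\cO(1/N)$.
\end{lem}

\begin{proof}
Outside an event of probability $\cO(1/N)$, all of the following hold:
\begin{itemize}
\item[(1)] $\|g\|\le N^2$, and $\cF(b)$ is empty or has a point whose slacks are all at least $N^{-10}/4$;
\item[(2)] $|e_j|\le Ns_j/2$ whenever $e_j$ is drawn;
\item[(3)] $r_j\|\xi_1+\dots+\xi_t\|\le N^{-3}r_{j-1}$ for all $t\le\tau$ in the $j$-th steered call, for every $j$;
\item[(4)] no steered call is unlucky.
\end{itemize}
For (1), use Markov's inequality and Lemma~\ref{lem:slater}. For (3), Doob's inequality bounds the failure probability by $nN^{-4}$ per level. For (2) and (4), use Lemma~\ref{lem:steer} and \eqref{eq:ideal}. The union bounds are harmless because $L=\cO(\log N)$. Assume (1)--(4) and $\cF(b)\neq\emptyset$. We prove by induction on $j$ that the $j$-th steered call does not abort and satisfies (R1)--(R5).

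\emph{(R1) and (R2) for $j=1$.} Since $|e_0^3|\le NK^{-6}\one$, the set $\cF(b_0)$ has a point $\bar z$ whose slacks are all at least $N^{-11}$. In particular, $x_0$ and $c_1$ exist. Since $\|g_0\|\le N^2+1$, we have $|q_{x_0,g_0}|\le N^3\le R_1^2$ on $\cH$, which gives (R1). Lemma~\ref{lem:center}(a) at $\bar z$ gives $S(\bar z)\le4nS(c_1)$. Hence $N^{-13}\one\le d_1\le\one$, and (R2) follows.

\emph{(R1) and (R2) for $j\ge2$.} Property (R1) follows from \eqref{eq:approx} at level $j-1$. Apply Lemma~\ref{lem:center}(c) at level $j-1$ with the small vector $e_{j-2}-e_{j-1}$. By (R4), the resulting $(\tilde c,\tilde\lam)$ is a $6\sqrt nR_{j-1}$-pair at $x_{j-1}$ for $(g_{j-1},b_{j-1})$. Since $\tilde c$ is interior to $\cH$, the center $c_j$ exists. By Lemma~\ref{lem:center}(b), $(c_j,\lam_j)$ is a pair of the same kind. Lemma~\ref{lem:cross} then gives
\[
\tfrac12\ip{\lam_{j-1}}{S(c_j)}+\tfrac12\ip{\lam_j}{S(c_{j-1})}\le216nR_{j-1}^2 .
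\]
All terms are nonnegative, so $S(c_j)\le432nS(c_{j-1})$ and $\lam_j\le432n\lam_{j-1}$. Since $R_j\le R_{j-1}$, this implies (R2).

\emph{(R3).} By (R2) and $\beta_j=N^{-3}\beta_{j-1}$, the test $s_j\le s_{j-1}/2$ is passed. By (2), both vectors in (R3) are bounded coordinatewise by $Ns_{j-1}$. By (R2), any $u$ with $|u|\le Ns_{j-1}$ satisfies
\[
\|u^1\|\le\sqrt n\,r_{j-1}/N\le r_{j-1}/8,\qquad|u^2|\le N^3K^{-4}R_j^2/d_j,\qquad|u^3|\le N^3K^{-4}d_j .
\]
This proves (R3). By (3), the vectors
\[
u_t:=e_{j-1}-e_j-\big(r_j(\xi_{t+1}+\dots+\xi_\tau),0,0\big),\qquad0\le t\le\tau,
\]
are small as well. They satisfy $(\gamma_t,b_j)=(g_{j-1},b_{j-1})+\Lambda u_t$. By Lemma~\ref{lem:transfer}, we have $y_0\in\cH$, so the call does not abort, and $\|y_0-x_{j-1}\|\le r_{j-1}/2$.

\emph{(R4) and (R5).} We claim that, for all $t\le\tau$,
\begin{equation}\label{eq:budget}
Z_t\le2\kappa_{j-1}r_{j-1}^2,\qquad\|y_t-y_0\|\le2\kappa_{j-1}r_{j-1}.
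\end{equation}
For $j=1$ this holds because $\|\gamma_t\|\le N^2+2$ and $\cH$ has diameter $\sqrt n$. For $j\ge2$, apply Lemma~\ref{lem:transfer} with $u_t$ and $y_t$. The point $\hat y$ is a proposal of the $j$-th steered call that lies in $\cH$ and within $2R_j$ of $x_{j-1}$. It therefore belongs to the set $\cY_\tau$ of level $j-1$. By (R5) at that level, the right-hand side of \eqref{eq:transfer} is at most $(\kappa_{j-1}+2)r_{j-1}^2$, which proves \eqref{eq:budget}. The second bound in \eqref{eq:budget} gives (R4). The first bound and (4) give (R5).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:1}]
By Lemma~\ref{lem:regular}, we may assume that the run is regular. Since $z_0=x_L^+$, part (a) follows from \eqref{eq:approx}. A point $y$ as in (b) belongs to the set $\cY_\tau$ of level $L$. Using (R5) and $\phi_g(z_0)\le\phi_g(x_L)$, we obtain
\[
\phi_g(y)-\phi_g(z_0)\ge r_L\|y-x_L\|-\kappa_Lr_L^2\ge(K-\sqrt K-\kappa_L)r_L^2\ge\tfrac34Kr_L^2 .\qedhere
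\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:2}}\label{sub:p2}

In this subsection, all pairs are at $x_L$ and for the true data $(g,b)$. In a regular run, summing (R4) gives
\begin{equation}\label{eq:tail}
\|x_L-x_{j-1}\|\le R_j\qquad\forall j\in[L].
\end{equation}
Let $\theta_j:=K^{-9}N^{-2j}$, which lies in $[K^{-10},K^{-9}]$. The coordinates with a small slack, and those with a small multiplier, in the scaling of level $j$ are
\[
I_j(z):=\{i:\gap(z_i)\le\theta_jd_{j,i}\},\qquad J_j(\lam):=\{i:|(B^*\lam)_i|\le\theta_jR_j^2/d_{j,i}\}.
\]
By (R2), both sets can only shrink as $j$ grows. We measure degeneracy by
\[
\nu_j:=\max\{|I_j(z)\cap J_j(\lam)|:(z,\lam)\text{ is an }R_{j+10}\text{-pair}\},
\]
with $\nu_j:=0$ if there is no such pair. The next lemma shows that low degeneracy at one level nearly determines the two sets at a later level.

\begin{lem}\label{lem:pattern}
Let $12\le j\le L$ and $W_j:=\{i:d_{j,i}<K^{-11}d_{j-11,i}\}$. In a regular run, every $R_j$-pair $(z,\lam)$ satisfies
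\[
|I_j(z)\setminus W_j|\le\nu_{j-11},\qquad|J_j(\lam)\cap W_j|\le\nu_{j-11}.
\]
\end{lem}

\begin{proof}
Write $m=j-11$. Apply Lemma~\ref{lem:center}(c) at level $j$ with the small vector $e_{j-1}$. By \eqref{eq:tail}, the resulting $(\tilde c,\tilde\lam)$ is a $6\sqrt nR_j$-pair.

If $i\in W_j$, then $d_{j,i}<K^{-11}R_m=R_j$, so $\gap(\tilde c_i)\le2d_{j,i}\le\theta_md_{m,i}$. If $i\notin W_j$, then
\[
|(B^*\tilde\lam)_i|\le2R_j^2/d_{j,i}\le2K^{-11}R_m^2/d_{m,i}\le\theta_mR_m^2/d_{m,i}.
\]
Thus $W_j\subseteq I_m(\tilde c)$ and $[n]\setminus W_j\subseteq J_m(\tilde\lam)$. It follows that
\[
I_j(z)\setminus W_j\subseteq I_m(z)\cap J_m(\tilde\lam),\qquad J_j(\lam)\cap W_j\subseteq I_m(\tilde c)\cap J_m(\lam).
\]
By Lemma~\ref{lem:cross}, $(z,\tilde\lam)$ and $(\tilde c,\lam)$ are $18\sqrt nR_j$-pairs, and hence $R_{m+10}$-pairs. Both right-hand sides therefore have at most $\nu_m$ elements.
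\end{proof}

Since few choices of the two sets remain, a union bound over them becomes possible.

\begin{lem}\label{lem:halve}
Let $12\le j<L$ and let $\nu\ge0$ be an integer. In the ideal experiment, the probability that the run is regular, $\nu_{j-11}\le\nu$ and $\nu_j>\nu/2$ is at most $N^{-2}$.
\end{lem}

\begin{proof}
Suppose that the event occurs, and let $k:=\lfloor\nu/2\rfloor+1$. Choose an $R_{j+10}$-pair $(z,\lam)$ whose sets $I=I_j(z)$ and $J=J_j(\lam)$ have at least $k$ common elements. For every $i$ we have $\gap(z_i)|(B^*\lam)_i|\le\ip\lam{S(z)}\le\theta_j^2R_j^2$. Together with Lemma~\ref{lem:pattern}, this gives
\begin{equation}\label{eq:IJ}
I\cup J=[n],\qquad|I\cap J|\ge k,\qquad|I\setminus W_j|\le\nu,\qquad|J\cap W_j|\le\nu .
\end{equation}

We first count the couples $(I,J)$ that satisfy \eqref{eq:IJ}. Outside the exceptional set $(I\setminus W_j)\cup(J\cap W_j)$, an index lies in $I$ alone if it is in $W_j$, and in $J$ alone otherwise. There are at most $2\nu$ exceptional indices, with two possibilities for each. So there are at most $(2n+1)^{2\nu}$ couples, and their list is $\cG_j$-measurable.

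Next, we attach an affine set to each couple. Write $x=x_{j-1}$, $H=\nabla^2f(x)$, $R=R_j$ and $\theta=\theta_j$, and let $o\in\{0,1\}^n$ be a vertex of $\cH$ nearest to $x$. Define
\[
\mathcal M_{I,J}:=\big\{\big(y'-A^*p-\nabla f(x)-H(z'-x),\ Az'\big):\ z',y'\in\R^n,\ z'_I=o_I,\ y'_J=0,\ p\in\R^l\big\}.
\]
This affine subset of $\R^{n+l}$ is $\cG_j$-measurable. Its dimension is at most $(n-|I|)+(n-|J|)+l\le n+l-k$. Let $D$ be the diagonal matrix with diagonal $d_j$, let $C:=(AD^2A^*)^{-1/2}$, and consider the scaling $\Theta(g',b'):=(Dg'/R^2,Cb')$. We claim that
\begin{equation}\label{eq:near}
\dist\big(\Theta(g,b),\Theta\mathcal M_{I,J}\big)\le6\sqrt n\,\theta\le\beta_j/K .
\end{equation}

To see this, note that $\|z-x\|\le2R$ by \eqref{eq:tail}, and that $R\le K^{-10}\le\theta$ because $j\ge12$. So for $i\in I$, the bound nearest to $z_i$ is $o_i$. Let $z'$ equal $o$ on $I$ and $z$ elsewhere. Let $y'$ equal $0$ on $J$ and $B^*\lam$ elsewhere. Since $\|CAD\|\le1$, we have
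\[
\|C(b-Az')\|\le\|D^{-1}(z-z')\|\le\sqrt n\,\theta,\qquad\|D(B^*\lam-y')\|/R^2\le\sqrt n\,\theta .
\]
Moreover, $\|x_L-z'\|\le R_{j+10}+\sqrt n\,\theta R$ and $\|\nabla f(x_L)-\nabla f(x)-H(x_L-x)\|\le R^2/2$. By the definition of a pair, some $p$ therefore satisfies
\[
\|g+\nabla f(x)+H(z'-x)+A^*p-B^*\lam\|\le2R_{j+10}+\sqrt n\,\theta R+R^2/2\le4\sqrt n\,\theta R .
\]
As $\|D\|\le R$, adding these estimates proves \eqref{eq:near}.

Finally, condition on $\cG_j$ and $e_j^1$. By Lemma~\ref{lem:steer}(a) and the definition of $\Sigma_j$, the vector $\Theta(g,b)$ is Gaussian with covariance $\beta_j^2I$. For a fixed couple $(I,J)$, condition \eqref{eq:near} confines $k$ orthonormal coordinates of this vector to fixed intervals of length $2\beta_j/K$. This has probability at most $K^{-k}$. Since $\nu\le2k$, the probability of the event is at most
\[
(2n+1)^{2\nu}K^{-k}\le\big((2n+1)^4/K\big)^k\le N^{-2}.\qedhere
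\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:2}]
We always have $\nu_1\le n$. Apply Lemma~\ref{lem:halve} with $j=1+11p$ and $\nu=\lfloor n/2^{p-1}\rfloor$, for $p=1,\dots,\lfloor\log_2n\rfloor+1$. The last of these levels is $L-11$. By Lemma~\ref{lem:regular} and \eqref{eq:ideal}, outside an event of probability $\cO(1/N)$, either $\cF(b)=\emptyset$, or the run is regular and $\nu_{L-11}=0$. Assume the latter.

Let $\|w\|\le R_L/4$ and $z=z(w)$. The optimality conditions of the projection give $\lam\ge0$ with
\[
\ip\lam{S(z)}=0,\qquad z-x_L+\nabla\phi_g(x_L)-w-B^*\lam\in\range A^* .
\]
By \eqref{eq:approx} and the nonexpansiveness of $\Pi_b$, we have $\|z-x_L\|\le\sqrt K\,r_L+R_L/4$. So $(z,\lam)$ is an $R_L$-pair, and Lemma~\ref{lem:pattern} gives $I_L(z)\subseteq W_L$ and $J_L(\lam)\cap W_L=\emptyset$.

If $i\notin W_L$, it follows that $0<z_i<1$. If $i\in W_L$, it follows that $(B^*\lam)_i\ne0$, so $z_i\in\{0,1\}$, and $z_i$ must be the bound nearest to the $i$-th coordinate of $x_L$. The set of vanishing slacks thus does not depend on $w$.
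\end{proof}

\section{Concluding Remarks}\label{sec:concl}

Theorem~\ref{thm:main} shows that local minimization over an arbitrary polytope has quasi-polynomial complexity after an inverse-polynomial perturbation of $(g,b)$. It is a statement about complexity only. The constants in \eqref{eq:par} rule out numerical experiments, and we have not analyzed rounding errors or inexact solutions of the convex subproblems.

We have not obtained a polynomial bound. One factor $\log n$ in the exponent is the number of times the degeneracy is halved. The other comes from the growth of $\kappa_j$ between levels. It is also open whether $b$ has to be perturbed, and whether a similar theorem holds for curved sets, such as the spectraplex and the Fantope used in the experiments of \cite{KM}. The counting in Lemma~\ref{lem:halve} is the step that relies most on polyhedrality.

\appendix
\section{Strict Feasibility of the Perturbed Problem}

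The following lemma is the reason why no Slater condition has to be assumed.

\begin{lem}\label{lem:slater}
With probability at least $1-N^{-2}$, the set $\cF(b)$ is empty or contains a point whose slacks are all at least $N^{-10}/4$.
\end{lem}

\begin{proof}
Fix $w\in\R^l$ with $\|w\|\le N^{-9}$, and let $E:=\{b'\in A\cH:b'+w\notin A\cH\}$. Since $A\cH$ is convex, the sets $E+kw$ for $k=0,1,\dots$ are pairwise disjoint. By (A3), $\Prb(b\in E+kw)\ge\Prb(b\in E)-kN^{-8}$. Summing over $0\le k<N^4$ gives $\Prb(b\in E)\le2N^{-4}$.

Apply this with $w$ equal to $\pm N^{-9}$ times each column of $A$. By convexity, with probability at least $1-N^{-2}$, either $b\notin A\cH$, or $b+Av\in A\cH$ for all $v$ with $\|v\|_1\le N^{-9}$. In the second case, write $b=Az$ with $z\in\cH$, and take $a:=N^{-10}$ and $v:=a(z-\one/2)$. Then $b+Av=Az'$ for some $z'\in\cH$. The point $(z'+a\one/2)/(1+a)$ lies in $\cF(b)$, and its slacks are all at least $a/4$.
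\end{proof}

{\small
\begin{thebibliography}{99}
\bibitem{AZ} A.~A. Ahmadi and J. Zhang. On the complexity of finding a local minimizer of a quadratic function over a polytope. \emph{Math. Program.}, 195, 2022.
\bibitem{ABPW} O. Angel, S. Bubeck, Y. Peres, and F. Wei. Local max-cut in smoothed polynomial time. In \emph{Proc. STOC}, 2017.
\bibitem{BV} R. Beier and B. V\"ocking. Typical properties of winners and losers in discrete optimization. \emph{SIAM J. Comput.}, 35(4), 2006.
\bibitem{BM} J.~V. Burke and J.~J. Mor\'e. On the identification of active constraints. \emph{SIAM J. Numer. Anal.}, 25(5), 1988.
\bibitem{CC} D. Cortild and C. Cartis. From worst-case to smoothed complexity in continuous optimization. arXiv:2611.14282, 2026.
\bibitem{DLN} L. Devroye, G. Lugosi, and G. Neu. Prediction by random-walk perturbation. In \emph{Proc. COLT}, 2013.
\bibitem{El} R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 23, 2013.
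\bibitem{ER} M. Etscheid and H. R\"oglin. Smoothed analysis of local search for the maximum-cut problem. \emph{ACM Trans. Algorithms}, 13(2), 2017.
\bibitem{FGHS} J. Fearnley, P.~W. Goldberg, A. Hollender, and R. Savani. The complexity of computing KKT solutions of quadratic programs. In \emph{Proc. STOC}, 2024. arXiv:2311.13738.
\bibitem{GL} S. Ghadimi and G. Lan. Stochastic first- and zeroth-order methods for nonconvex stochastic programming. \emph{SIAM J. Optim.}, 23(4), 2013.
\bibitem{GGM} Y. Giannakopoulos, A. Grosz, and T. Melissourgos. On the smoothed complexity of combinatorial local search. In \emph{Proc. ICALP}, 2024. arXiv:2211.07547.
\bibitem{HLY} G. Haeser, H. Liu, and Y. Ye. Optimality condition and complexity analysis for linearly-constrained optimization without differentiability on the boundary. \emph{Math. Program.}, 178, 2019.
\bibitem{KMM} W. Kong, J.~G. Melo, and R.~D.~C. Monteiro. Iteration complexity of an inner accelerated inexact proximal augmented Lagrangian method based on the classical Lagrangian function. \emph{SIAM J. Optim.}, 33(1), 2023.
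\bibitem{KM} W. Kong and R.~D.~C. Monteiro. An accelerated inexact dampened augmented Lagrangian method for linearly-constrained nonconvex composite optimization problems. arXiv preprint, October 2021; revised February 2023.
\bibitem{LMX} Q. Lin, R. Ma, and Y. Xu. Inexact proximal-point penalty methods for constrained non-convex optimization. arXiv:1908.11518, 2019.
\bibitem{LLX} W. Liu, Q. Lin, and Y. Xu. Lower complexity bounds of first-order methods for affinely constrained composite non-convex problems. arXiv:2502.17770, 2025.
\bibitem{PV} P.~M. Pardalos and S.~A. Vavasis. Open questions in complexity theory for numerical optimization. \emph{Math. Program.}, 57, 1992.
\bibitem{ST03} D.~A. Spielman and S.-H. Teng. Smoothed analysis of termination of linear programming algorithms. \emph{Math. Program.}, 97, 2003.
\bibitem{ST04} D.~A. Spielman and S.-H. Teng. Smoothed analysis of algorithms: Why the simplex algorithm usually takes polynomial time. \emph{J. ACM}, 51(3), 2004.
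\bibitem{SR} J.~E. Spingarn and R.~T. Rockafellar. The generic nature of optimality conditions in nonlinear programming. \emph{Math. Oper. Res.}, 4(4), 1979.
\bibitem{VY} S.~A. Vavasis and Y. Ye. A primal-dual interior point method whose running time depends only on the constraint matrix. \emph{Math. Program.}, 74, 1996.
\bibitem{Ye} Y. Ye. On the complexity of approximating a KKT point of quadratic programming. \emph{Math. Program.}, 80, 1998.
\bibitem{ZL} J. Zhang and Z.-Q. Luo. A proximal alternating direction method of multiplier for linearly constrained nonconvex minimization. \emph{SIAM J. Optim.}, 30(3), 2020.
\end{thebibliography}}
\end{document}
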